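\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathbf g}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Oscillatory Singularities without Symmetry for the Einstein Vacuum Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper concerns big bang singularities for the Einstein vacuum equations in $3+1$ dimensions:
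\begin{equation}\label{eq:ein}
\Ric(\g)=0.
\end{equation}
For $v\in\mathbb R^3$ write $\Sigma v=v^1+v^2+v^3$ and $Q(v)=v^1v^2+v^2v^3+v^3v^1$, and let $Q(\cdot,\cdot)$ be the associated bilinear form. The basic example is the Kasner metric, which is singular at $\tau=+\infty$:
\begin{equation}
-e^{-2\Sigma\beta}d\tau^2+\sum_a e^{-2\beta^a}(dx^a)^2,\qquad \beta=\tau v,\quad Q(v)=0,\quad \Sigma v>0.
\end{equation}
Belinskii, Khalatnikov and Lifshitz \cite{BKL1,BKL2} (see also Misner \cite{M}) predicted that a general solution follows, at each point of space, an infinite sequence of Kasner metrics. Each one turns into the next by a bounce
\begin{equation}
v\mapsto R_bv=v+2v^br_b.
\end{equation}
Here $b$ is the index of the negative entry of $v$, and $r_b$ has entry $-1$ in place $b$ and $+1$ in the other two places. The reflection $R_b$ preserves $Q$.

For spatially homogeneous solutions, oscillation was proved by Ringstr\"om \cite{R}, and solutions following given sequences of bounces were constructed in \cite{Be,LHWG,RT1,BD}. Berger and Moncrief \cite{BM} obtained oscillatory solutions with one Killing field by transforming homogeneous ones. Li \cite{Li} established a bounce in Gowdy symmetry. The singularities that have been constructed or proved stable without symmetry, as in \cite{AR,FL,FRS}, do not oscillate. For the oscillatory case there are formal analyses \cite{DHN,DB,RT2}. To our knowledge it has remained open whether even one solution without symmetry has a singularity of this type.

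We show that such solutions exist, by prescribing the oscillations and solving from the singularity. Let $X_1,X_2,X_3$ be left invariant vector fields on $S^3=SU(2)$ with $[X_1,X_2]=X_3$ and cyclically, and let $\sigma^a$ be the dual forms. Fix an irrational $u_0>1$ whose continued fraction has bounded partial quotients. Put $v_0=(-1,1+1/u_0,1+u_0)$ and $v_{n+1}=R_{b_n}v_n$, where $(b_n,a_n,c_n)$ are the indices of the entries of $v_n$ in increasing order. In this order
\begin{equation}\label{eq:vn}
v_n=w_n\Big(-1,\,1+\frac1{u_n},\,1+u_n\Big),\quad
u_{n+1}=\max\Big(u_n-1,\frac1{u_n-1}\Big),\quad w_{n+1}=\Big(1-\frac1{u_n}\Big)w_n.
\end{equation}
With $d_n=-\frac12\log(4w_n)$ and a large constant $\Lambda=\Lambda(u_0)$, define lines $\ell_n(\tau)$ and vectors $\xi_n$ by
\begin{align*}
\ell_0&=(d_0,\Lambda/u_0,\Lambda u_0)+(\tau-1)v_0, & \ell_{n+1}&=R_{b_n}\ell_n-2d_nr_{b_n},\\
\xi_0&=(0,1/u_0,-u_0), & \xi_{n+1}&=R_{b_n}\xi_n,
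\end{align*}
and define $\tau_n$ by $\ell_n^{b_n}(\tau_n)=d_n$. Given a function $s$ on $S^3$, our profile is
\begin{equation}\label{eq:beta0}
\beta_0=\ell_0+s\xi_0-\frac12\sum_{n\ge0}r_{b_n}\log\big(1+e^{4\psi_n}\big),\qquad
\psi_n=w_n(\tau-\tau_n)-s(x)\xi_n^{b_n}.
\end{equation}

Let $\rho=\sqrt\tau$. A smooth function belongs to $\cO(\mu)$ if each of its derivatives with respect to $\partial_\tau$ and the $X_a$ is $O(\rho^Ce^{-\mu\rho})$, with $C$ depending on the derivative. We call it \emph{tempered} if it is in $\cO(0)$, \emph{small} if it is in $\cO(\mu)$ for some $\mu>0$, and \emph{negligible} if it is in $\cO(\mu)$ for all $\mu$. For tensors these words refer to components in the frame $\partial_\tau,X_a$. On a sequence of intervals they refer to uniform bounds.

\begin{theorem}\label{thm:main}
Let $u_0$ be as above and let $s\in C^\infty(S^3)$. Then for some $\tau_*<\infty$ there is a smooth solution of \eqref{eq:ein} on $(\tau_*,\infty)\times S^3$ of the form
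\begin{equation}\label{eq:form}
\g=-e^{-2\Sigma\beta}d\tau^2+\sum_ae^{-2\beta^a}\theta^a\otimes\theta^a+h,
\end{equation}
where the $\theta^a$ are $\tau$-dependent one-forms on $S^3$, $\beta-\beta_0$ and $\theta^a-\sigma^a$ are small, and $h$ is negligible. It has the following properties.

{\rm(i)} On intervals $J_n\subset(\tau_{n-1},\tau_n)$ of length comparable to $\tau_n$, the Weingarten map of the slices divided by its trace equals $\diag(v_n)/\Sigma v_n$ up to a small error.

{\rm(ii)}  Every causal curve that is inextendible towards increasing $\tau$ has finite length in that direction, and its projection to $S^3$ converges. Along it the Kretschmann scalar $\cK=R_{\mu\nu\kappa\lambda}R^{\mu\nu\kappa\lambda}$ satisfies
$$
\limsup\cK=+\infty,\qquad \liminf\cK=-\infty.
$$

{\rm(iii)} Let $\mathcal U\subset S^3$ be open and connected, and suppose that no nonzero right invariant vector field annihilates $s$ on $\mathcal U$. Then for every $\tau'\ge\tau_*$ there is no nonzero Killing field on $(\tau',\infty)\times\mathcal U$.

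{\rm(iv)} If a region $\tau>\tau'$ embeds isometrically, preserving time orientation, in the solution constructed from $u_0$ and $\tilde s$, then $s=\tilde s\circ\Phi$ for a diffeomorphism $\Phi$ with $\Phi_*X_a=\pm X_a$.
\end{theorem}

\begin{remark}
No smallness or analyticity is required of $s$. If $s$ is the restriction to $S^3$ of a nonzero linear function on $\mathbb R^4$, then (iii) applies to every $\mathcal U$. The solution then has no symmetry near any point of the singularity. The sequence $u_n$ can be periodic or aperiodic.
\end{remark}

\begin{remark}
By (iv), $s$ is a true degree of freedom. The general solution is expected to depend on four functions, however, and here the Kasner exponents are asymptotically independent of $x$. We do not prove that oscillation is generic or stable.
\end{remark}

\begin{remark}
The plan of the proof comes from the work of Lindblad and Soffer \cite{LS} on long range scattering for the Klein--Gordon equation. One improves a profile given by an ODE until its error decays faster than the energy estimate can amplify it, and then solves from infinity. The constant in that estimate need not be small. Fournodavlos and Luk \cite{FL} used a scheme of this kind for Kasner-like singularities, and our treatment of the wave gauge is as in Hintz \cite{Hi}. The variables used during a bounce are a version of the Iwasawa variables of \cite{DHN,DB}.
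\end{remark}

The profile is found as follows. Consider $\g=-N^2d\tau^2+g$ with $N=\sqrt{\det g}$, the determinant being taken in the frame $X_a$. With $'=\partial_\tau$, $K=\frac12g^{-1}g'$ and $\nabla$ the connection of $g$, we have
\begin{equation}\label{eq:adm}
N^2\Ric(\g)^i{}_j=(K'+F)^i{}_j,\qquad F^i{}_j=N^2\Ric(g)^i{}_j-N\nabla^i\nabla_jN.
\end{equation}
For $g=\sum e^{-2\beta^a}\sigma^a\otimes\sigma^a$, the largest terms in the diagonal equations give
\begin{equation}\label{eq:ode}
\beta''=-\frac12\sum_br_b\,e^{-4\beta^b}.
\end{equation}
For a small constant $\eta>0$ put
$$
I_n=[(1-2\eta)\tau_n,(1+2\eta)\tau_n],\qquad J_n=[(1+\eta)\tau_{n-1},(1-\eta)\tau_n].
$$
Section 2 contains the proof of:

\begin{prop}\label{prop:ode}
The functions $\beta_0^a$ and $e^{-\beta_0^a}$ are tempered. On $J_n$ the functions $\beta_0-\ell_n-s\xi_n$ and $e^{-\beta_0^a}$ are small. On $I_n$, with $b=b_n$, the functions $e^{\beta_0^b-\beta_0^a}$, $a\ne b$, are small, and up to small errors
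\begin{equation}\label{eq:taub}
\beta_0'=v_n-w_n(1+\tanh2\psi_n)r_b,\qquad e^{-2\beta_0^b}=2w_n\sech2\psi_n.
\end{equation}
In particular $\beta_0$ solves \eqref{eq:ode} up to a small error.
\end{prop}

\begin{remark}
Formula \eqref{eq:taub} is Taub's solution \cite{T}, and it dictates the logarithmic shifts $d_n$. In general a bounce also rotates the Kasner axes \cite{BKL2}, by an amount involving spatial derivatives of the data. For \eqref{eq:beta0} the rotation begun in each bounce is undone by its end, and $Q(v_n,\xi_n)=0$ gives the momentum constraint. This is why $s$ can be arbitrary.
\end{remark}

\begin{theorem}\label{thm:formal}
There is a metric $\g_*$ of the form \eqref{eq:form}, with $h=0$ and with $\beta-\beta_0$ and $\theta^a-\sigma^a$ small, whose Ricci tensor is negligible. The corrections to $\beta_0$ and $\sigma^a$ have asymptotic expansions with $k$th term in $\cO(\epsilon+k\delta)$, for some $\epsilon,\delta>0$.
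\end{theorem}

\section{The leading asymptotics for the ODE}

\begin{lemma}\label{lem:billiard}
Let $y_n=\ell_n(\tau_n)=\ell_{n+1}(\tau_n)$. If $\Lambda$ is fixed large enough, then with constants depending only on $u_0$,
$$
\tau_n\sim\tau_{n+1}-\tau_n\sim w_n^{-2},\qquad y_n^{a_n}\sim y_n^{c_n}\sim w_n^{-1},\qquad |\xi_n|\lesssim1.
$$
\end{lemma}

\begin{proof}
The $u_n$ are bounded by hypothesis, and hence bounded away from $1$ by \eqref{eq:vn}. Thus $w_{n+1}/w_n$ stays in a compact subset of $(0,1)$ and $|d_n|\lesssim n+1$. In the order $(b_n,a_n,c_n)$ we have $v_{n+1}=w_n(1,1/u_n-1,u_n-1)$. So $b_{n+1}=a_n$, while $(a_{n+1},c_{n+1})$ is $(b_n,c_n)$ if $u_n>2$ and $(c_n,b_n)$ if $u_n<2$. Moreover
\begin{equation}\label{eq:step}
\tau_{n+1}-\tau_n=(y_n^{a_n}-d_{n+1})/w_{n+1},\qquad y_{n+1}=y_n+(\tau_{n+1}-\tau_n)v_{n+1}.
\end{equation}
Put $p_n=u_nw_ny_n^{a_n}$ and $q_n=w_ny_n^{c_n}/u_n$, so that $p_0=q_0=\Lambda$. If $u_n>2$, then \eqref{eq:step} gives
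$$
(p_{n+1},q_{n+1})=\big((1-1/u_n)p_n,\ q_n+p_n/u_n\big)+O((n+1)w_n).
$$
If $u_n<2$, the same holds with the two entries on the right exchanged.

First omit the errors. Then $p_n,q_n>0$ and $p_n+q_n=2\Lambda$. A step with an exchange gives $p_{n+1}\ge\Lambda$. A step without one gives $p_{n+1}\ge p_n/2$, and the number of consecutive steps of this kind is bounded. Hence $p_n\sim\Lambda$, and $q_{n+1}\gtrsim p_n$ gives $q_n\sim\Lambda$. The linear maps above have norm one for $|p|+|q|$, and the sum of the errors is bounded independently of $\Lambda$. For large $\Lambda$ the true sequences therefore satisfy $p_n\sim q_n\sim\Lambda$, and $y_n^{a_n}\ge2|d_{n+1}|$. The bounds for $\tau_n$ now follow from \eqref{eq:step} and $\tau_0=1$.

Finally, $Q(\xi_n)=-1$ and $Q(\xi_n,v_n)=0$, since these hold for $n=0$. Write $\xi_n=\zeta_n+t_nv_n$ with $\zeta_n^{b_n}=0$. The two relations force $\zeta_n=\pm(0,1/u_n,-u_n)$ in the order $(b_n,a_n,c_n)$. Since $R_{b_n}\zeta_n=\zeta_n$, we get $(t_{n+1}-t_n)v_{n+1}=\zeta_n-\zeta_{n+1}$. Summing gives $|t_n|\lesssim w_n^{-1}$, so $\xi_n$ is bounded.
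\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ode}]
We have $\ell_{m+1}+s\xi_{m+1}=\ell_m+s\xi_m-2\psi_mr_{b_m}$. Hence for every $n$
\begin{equation}\label{eq:resum}
\beta_0=\ell_n+s\xi_n-\frac12\sum_{m<n}r_{b_m}\log(1+e^{-4\psi_m})-\frac12\sum_{m\ge n}r_{b_m}\log(1+e^{4\psi_m}).
\end{equation}
If $|\tau-\tau_m|\ge\eta\tau_m$, Lemma \ref{lem:billiard} gives $|\psi_m|\ge c\max(\rho,\sqrt{\tau_m})-C$, and the $\tau_m$ grow geometrically. So both sums in \eqref{eq:resum} are small on $J_n$. On $I_n$ they are small after the term $m=n$ is removed. That term, together with $\ell_n^b+s\xi_n^b=d_n-\psi_n$, gives \eqref{eq:taub}.

It follows that $\beta_0$ is tempered and stays within a bounded distance of the broken line $\ell(\tau)$ with corners $y_n$. At the corner $y_n$ the entry $b_n$ equals $d_n$, which is bounded below and is $O(\log\rho)$. The other two entries are comparable to $\rho$. Since $b_{n-1}\ne b_n$, linear interpolation shows that every entry of $\ell$ is bounded below everywhere and is at least $c\rho-C$ on $J_n$. On $I_n$ we have $|\ell-y_n|\le C\eta\rho$. For small $\eta$ this gives $\beta_0^a-\beta_0^{b_n}\ge c\rho-C$ for $a\ne b_n$. The remaining assertions follow.
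\end{proof}

We record three consequences. The products $e^{-\beta_0^a-\beta_0^b}$, $a\ne b$, are small everywhere. On $I_n\cup J_n$ we have $w_n\sim1/\rho$ and $|v_n^a-v_n^b|\sim1/\rho$ for $a\ne b$. For large $\tau$, the interval $[\tau,(1+\eta/2)\tau]$ lies in one of the $I_n$ or $J_n$.

\section{The leading asymptotics for the PDE}
Let $\theta^a=\sum_i\Theta^a{}_i\sigma^i$ be a coframe with dual frame $e_a$, and put
$$
\alpha_a=e^{-\beta^a},\quad A_a=\alpha_a^2,\quad g=\sum_aA_a\theta^a\otimes\theta^a,\quad N=\alpha_1\alpha_2\alpha_3.
$$
Let $\nu_1=\theta^1([e_2,e_3])$, and cyclically. From now on matrices refer to the frame $e_a$, so that $F^a{}_b=\theta^a(Fe_b)$ with $F$ defined by \eqref{eq:adm}. We let $\varepsilon_{abc}$ be the sign of the permutation $(a,b,c)$.

\begin{lemma}\label{lem:F}
$F^a{}_a$ is a quadratic form in $(A_1,A_2,A_3)$, and for $a\ne b$, $F^a{}_b$ is $A_b$ times a linear form. The coefficients are polynomials in $\Theta$, $\Theta^{-1}$ and spatial derivatives of $\Theta$ and $\beta$. The same holds for $N^2\Ric(g)$, and for $N^2\nabla^2\phi$ if derivatives of $\phi$ are allowed in the coefficients.

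The term with $A_b^2$ in $F^a{}_a$ is $-\frac12r_b^a\nu_b^2A_b^2$. If $\Theta=I$ and $a,b,c$ are distinct, the term with $A_b^2$ in $F^a{}_b$ is $\frac12\varepsilon_{abc}X_c(A_b^2)$.
\end{lemma}

\begin{proof}
Let $\hat e_a=e_a/\alpha_a$ be the orthonormal frame and $c_{abd}=g([\hat e_a,\hat e_b],\hat e_d)$. Put $n_1=c_{231}$, and cyclically. For distinct $a,b,c$,
\begin{equation}\label{eq:struct}
N\hat e_a=\alpha_b\alpha_ce_a,\qquad Nn_b=A_b\nu_b,\qquad
Nc_{abb}=\alpha_b\alpha_c\big(\theta^b([e_a,e_b])+e_a\beta^b\big).
\end{equation}
The connection coefficients are $\omega_{abd}=g(\nabla_{\hat e_a}\hat e_b,\hat e_d)=\frac12(c_{abd}-c_{bda}+c_{dab})$. So the orthonormal components $\hat F_{ab}$ are homogeneous polynomials of degree four in the $\alpha$'s, with coefficients as stated. Replacing $\alpha_d$ by $-\alpha_d$ reverses $\hat e_d$ and changes neither $g$ nor the coefficients. Hence $\hat F_{aa}$ is even in each $\alpha_d$, and $\hat F_{ab}$ is $\alpha_a\alpha_b$ times an even polynomial. Since $F^a{}_b=\alpha_b\hat F_{ab}/\alpha_a$, the first assertion follows. The other two tensors are treated in the same way.

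By \eqref{eq:struct}, the monomial $\alpha_b^4$ comes only from $n_b^2$. The latter enters the diagonal entries of $\Ric(g)$ with coefficient $\frac12$ in place $b$ and $-\frac12$ in the other places, as on the Heisenberg group.

The monomial $\alpha_1^3\alpha_2$ in $\hat F_{12}$ comes only from terms containing $n_1$. We have
$$
\Ric(\hat e_1,\hat e_2)=\hat e_3\omega_{123}-\hat e_1\omega_{323}+\omega_{121}\omega_{313}-\omega_{321}\omega_{113}-\sum_dc_{31d}\,\omega_{d23}.
$$
Here the terms with $n_1$ are $-\frac12\hat e_3n_1+n_1c_{311}$. In $\nabla^2N(\hat e_1,\hat e_2)$ the only one is $\frac12n_1\hat e_3N$. If $\Theta=I$, then $n_1=e^{-\beta^1+\beta^2+\beta^3}$ and $c_{311}=\hat e_3\beta^1$. The total contribution to $\hat F_{12}$ is then $2N^2n_1\hat e_3\beta^1$, and the contribution to $F^2{}_1$ is $-\frac12X_3(A_1^2)$. The other cases follow by cyclic permutation and by the automorphism $(X_1,X_2,X_3)\mapsto(-X_1,X_3,X_2)$.
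\end{proof}

The ratios $A_a/A_b$ are exponentially large at some times and exponentially small at others. We use unknowns for which they do not appear in the equations. Let $U=(\Theta,\beta,P)$, where $P$ is a matrix with zero diagonal. With $\lambda_{ab}=A_b/(A_a+A_b)$, define matrices $\Gamma$ and $K$ by
\begin{equation}\label{eq:GK}
\Gamma^a{}_a=0,\quad K^a{}_a=-(\beta^a)',\qquad
\Gamma^a{}_b=\lambda_{ab}P_{ab},\quad K^a{}_b=\tfrac12\lambda_{ab}(P_{ab}+P_{ba})\quad(a\ne b).
\end{equation}
If $A=\diag(A_a)$, then identically
\begin{equation}\label{eq:id}
2AK=A'+A\Gamma+\Gamma^TA.
\end{equation}
Thus, when $\Theta'=\Gamma\Theta$, the matrix $K$ represents $\frac12g^{-1}g'$, and the right side of \eqref{eq:adm} is represented by
$$
\cE=K'+K\Gamma-\Gamma K+F.
$$
With the symmetric matrix $S=AK$, \eqref{eq:id} gives $A\cE=S'-2SA^{-1}S+\Gamma^TS+S\Gamma+AF$, which is symmetric. Therefore $\cE^a{}_b=\lambda_{ab}(\cE^a{}_b+\cE^b{}_a)$ for $a\ne b$, and it suffices to solve
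\begin{equation}
\Psi(U):=\big(\Theta'-\Gamma\Theta,\ \cE+\cE^T\big)=0.
\end{equation}
This system has three more unknowns than equations, because the orthonormal frame may be rotated. We shall use this freedom differently on $I_n$ and $J_n$.

Our first approximation is $U_0=(I,\beta_0,P_0)$, where for distinct $a,b,c$
$$
(P_0)_{ba}=-2\varepsilon_{abc}\sum_{n:\,b_n=b}w_nX_c\tanh2\psi_n.
$$
As in the proof of Proposition \ref{prop:ode}, $P_0$ is small on $J_n$, and on $I_n$ all terms except the $n$th have a small sum. On $I_n$, with $b=b_n$, the weights $\lambda_{ba}=1-\lambda_{ab}$ are small. Consequently:
\begin{equation}\label{eq:background}
\begin{gathered}
\Gamma_0\ \text{and}\ (P_0)_{ab}\sech(\beta_0^a-\beta_0^b)\ \text{are small everywhere},\\
K_0+\diag(\beta_0')\ \text{is small, except for column $b_n$ on $I_n$}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:first}
$\Psi(U_0)$ is small.
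\end{lemma}

\begin{proof}
The first component is $-\Gamma_0$, and the commutator in $\cE$ is small. On $J_n$, both $K_0'$ and $F$ are small. On $I_n$, with $b=b_n$, all monomials in $F$ other than $A_b^2$ are small. The diagonal equations then reduce to \eqref{eq:ode}. Off the diagonal only column $b$ remains. There, up to small errors,
$$
(K_0^a{}_b)'=-\varepsilon_{abc}X_c\big(2w_n^2\sech^22\psi_n\big)=-\tfrac12\varepsilon_{abc}X_c(A_b^2)=-F^a{}_b.\qedhere
$$
\end{proof}

\section{Higher order asymptotics and existence at the singularity}
By Lemma \ref{lem:F}, $\Psi(U)$ is a polynomial in derivatives of $U$ and in $\Theta^{-1}$, $A_a$ and $\lambda_{ab}$. These last quantities, and all their derivatives with respect to $U$, are tempered whenever $U-U_0$ is small. Let $L_0$ be the linearization of $\Psi$ at $U_0$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
\Psi(U+V)-\Psi(U)-L_0V\in\cO(\mu+\epsilon),\qquad\text{if}\quad U-U_0\in\cO(\epsilon),\ V\in\cO(\mu),\ \mu\ge\epsilon.
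\end{equation}
Fix $\epsilon>0$ so that the finitely many small quantities in Sections 2 and 3, and the small coefficients in the next proof, belong to $\cO(\epsilon)$.

\begin{lemma}\label{lem:inverse}
There is $\delta\in(0,\epsilon]$ with the following property. If $\mu\ge\epsilon$ and $f=(f_\Theta,(f_{ab}))\in\cO(\mu)$, with $f_{ab}=f_{ba}$, then there is $V\in\cO(\mu)$ with $L_0V-f\in\cO(\mu+\delta)$.
\end{lemma}

\begin{proof}
Write $V=(\vartheta,\gamma,p)$ for the variation of $(\Theta,\beta,P)$, and $\dot\Gamma$ for the variation of $\Gamma$. We first solve on a single interval, discarding the terms of $L_0V$ that have small coefficients. By \eqref{eq:background} these include all terms containing $\Gamma_0$. They also include the terms in which $\lambda_{ab}$ is varied, since its derivatives contain the factor $\lambda_{ab}\lambda_{ba}$.

On $J_n$ we take $p$ antisymmetric. The variation of $K$ is then diagonal, $\dot\Gamma^a{}_b=\lambda_{ab}p_{ab}$, and the variation of $F$ is discarded. Since $\lambda_{ab}+\lambda_{ba}=1$, the equations are
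\begin{equation}\label{eq:linJ}
(v_n^b-v_n^a)p_{ab}=f_{ab}\quad(a\ne b),\qquad \vartheta'=\dot\Gamma+f_\Theta,\qquad -2(\gamma^a)''=f_{aa}.
\end{equation}

On $I_n$ let $(b,a,c)=(b_n,a_n,c_n)$, and take $p_{ab}=p_{cb}=0$ and $p_{ca}=-p_{ac}$. The only entries of $\dot\Gamma$ that remain are $\lambda_{ac}p_{ac}$ and $\lambda_{ca}p_{ca}$. The only off-diagonal variations of $K$ that remain are $\frac12p_{ba}$ and $\frac12p_{bc}$, in column $b$. Off the diagonal, $K_0$ and the variation of $F$ also survive only in column $b$. By \eqref{eq:taub}, $(\beta_0^c-\beta_0^a)'=v_n^c-v_n^a$ up to a small error. The equations are therefore
\begin{equation}\label{eq:linI}
\begin{aligned}
(v_n^c-v_n^a)p_{ac}&=f_{ac},\\
\vartheta'&=\dot\Gamma+f_\Theta,\\
-(\gamma^d)''+8r_b^dw_n^2\sech^2(2\psi_n)\,\gamma^b&=\tfrac12f_{dd}+T_d(\vartheta), &&d=1,2,3,\\
\tfrac12p_{bd}'&=f_{bd}+\tilde T_d(p_{ac},\vartheta,\gamma), &&d=a,c.
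\end{aligned}
\end{equation}
Here $T_d$ and $\tilde T_d$ are linear spatial differential operators with tempered coefficients. We solve these equations in the order written, taking $d=b$ first in the third line. The homogeneous equation for $\gamma^b$ has the tempered solutions $\tanh2\psi_n$ and $2\psi_n\tanh2\psi_n-1$, with Wronskian $2w_n$.

In both cases the solution is obtained from $f$ by finitely many differentiations, multiplications by tempered functions, and integrations in $\tau$. We start all integrations at the right endpoint.

Now let $t_j=\kappa^j$, where $\kappa^4=1+\eta/2$. Take a partition of unity $\chi_j(\tau)$ with bounded derivatives and with $\chi_j$ supported in $(t_j,t_{j+2})$. For large $j$ the interval $[t_{j-2},t_{j+2}]$ lies in some $I_n$ or $J_n$. Let $V^j$ be the solution of \eqref{eq:linI} or \eqref{eq:linJ} on this interval with source $\chi_jf$. It vanishes near $t_{j+2}$, and each of its derivatives is bounded, uniformly in $j$, by
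$$
C\rho^C\exp\big(-\mu\max(\rho,\sqrt{t_j})\big).
$$
In particular $V^j\in\cO(\mu\sqrt\kappa)$ on $[t_{j-2},t_{j-1}]$. Multiply $V^j$ by a cutoff that rises from $0$ to $1$ on this last interval, and sum over large $j$. The sum $V$ is in $\cO(\mu)$. The discarded terms are in $\cO(\mu+\epsilon)$, and the errors from the cutoffs are in $\cO(\mu\sqrt\kappa)$. So we can take $\delta=\epsilon(\sqrt\kappa-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
Lemmas \ref{lem:first} and \ref{lem:inverse}, with \eqref{eq:taylor}, give inductively $U_{k+1}=U_k+V_k$ such that $V_k$ and $\Psi(U_k)$ belong to $\cO(\epsilon+k\delta)$. These classes are unaffected by changes for bounded $\tau$. We may therefore cut off $V_k$ so that $|V_k|\le2^{-k-4}$, and so that for $k\geq1$ its derivatives of order at most $k$ are bounded by $2^{-k}e^{-(\epsilon+(k-1)\delta)\rho}$. Then $U=U_0+\sum V_k$ satisfies $U-U_k\in\cO(\epsilon+k\delta)$ for every $k$, and $\Psi(U)$ is negligible.

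Let $\g_*=-N^2d\tau^2+g$ be the corresponding metric. It and its inverse have derivatives that are $O(e^{C\rho})$, so negligible errors remain negligible in all computations below. Since $\tr\Gamma=0$ and $\Theta\to I$, the function $\det\Theta-1$ is negligible. So is $N-\sqrt{\det g}$, and by \eqref{eq:adm} so are the spatial components of $\Ric(\g_*)$.

It remains to treat the constraints. Let $G$ be the Einstein tensor of $\g_*$, and put $\cC=2G(\partial_\tau,\partial_\tau)$ and $\cM_j=G(\partial_\tau,X_j)$. Let $\pi=K-(\tr K)I$, and let $\dv$ be the divergence for $\sigma^1\wedge\sigma^2\wedge\sigma^3$. Up to negligible errors, the Gauss and Codazzi equations read
\begin{align*}
\cC&=(\tr K)^2-\tr K^2+N^2\tr\Ric(g),\\
\cM_j&=\dv(\pi X_j)+\sum_a\pi^a{}_aX_j\beta^a-\sum_{a,b}\pi^b{}_a\,(\mathcal L_{X_j}\theta^a)(e_b).
\end{align*}
Both are tempered. On $J_n$, up to small errors, they equal $2Q(v_n)=0$ and $2Q(v_n,\xi_n)X_js=0$. Here we used that $(\mathcal L_{X_j}\sigma^a)(X_a)=0$ for each $a$.

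The spatial part of $G$ is $\frac12N^{-2}\cC g$, up to a negligible error. Contracting the Bianchi identity with $\partial_\tau$ and with $X_j$ gives, again up to negligible errors,
$$
\cC'=2\dv(N^2g^{-1}\cM),\qquad \cM_j'=\tfrac12X_j\cC.
$$
The tensor $N^2g^{-1}$ has coefficients $A_aA_b$ with $a\ne b$, so it is in $\cO(\epsilon)$. Suppose that $\cM\in\cO(\mu)$ for some $\mu\ge0$. Integrate the first equation from $\tau$ to a point of $J_n$ and let $n\to\infty$. This gives $\cC\in\cO(\mu+\epsilon)$, and in the same way the second equation gives $\cM\in\cO(\mu+\epsilon)$. By induction $\cC$ and $\cM$ are negligible, and hence so is $\Ric(\g_*)$.
\end{proof}

To pass to an exact solution we use a frame adapted to the scale of the curvature. Put
$$
\Omega=2\rho N,\qquad Z_0=\partial_\rho=2\rho\,\partial_\tau,\qquad Z_a=\Omega\hat e_a.
$$
Then $\g_*(Z_\mu,Z_\nu)=\Omega^2m^0_{\mu\nu}$ with $m^0=\diag(-1,1,1,1)$. Let $\mathcal B$ be the algebra of functions that are bounded together with all their $Z$-derivatives. It contains the small functions.

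\begin{lemma}\label{lem:frame}
The coefficients of $[Z_\mu,Z_\nu]$ in the frame $Z$, the functions $Z_\mu\log\Omega$, and the functions $\dv Z_a$ belong to $\mathcal B$.
\end{lemma}

\begin{proof}
By \eqref{eq:struct}, $Z_a$ is a small vector field. Hence $\dv Z_a$ and $Z_a\log\Omega$ are small. The coefficients of $[Z_a,Z_b]$ are small, except for $\pm2\rho A_c\nu_c$ with $c$ the third index. For $d\ne a$, the coefficient of $Z_d$ in $[Z_0,Z_a]$ is, up to a negligible error,
$$
-2\rho\,\frac{\alpha_d}{\alpha_a}\Gamma^d{}_a=-\rho P_{da}\sech(\beta^a-\beta^d).
$$
This is small by \eqref{eq:background}. The remaining coefficients and $Z_0\log\Omega$ are, up to negligible errors, linear combinations of $1/\rho$ and the $\rho(\beta^a)'$.

It thus suffices to consider $\rho\beta'$ and $\rho A_c$. By Proposition \ref{prop:ode}, on $I_n$ and $J_n$ each equals, up to a small error, $\rho w_n$ times a function of $\psi_n$ that is bounded with all its derivatives. Since $\rho w_n\sim1$, $Z_0\psi_n=2\rho w_n$ and $Z_a\psi_n$ is small, they belong to $\mathcal B$.
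\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{thm:main}]
For $\g=\g_*+h$ let $W=\tr_{\g}(\nabla^{\g}-\nabla^{\g_*})$. We solve the reduced equation
\begin{equation}\label{eq:reduced}
\Ric(\g)=\tfrac12\mathcal L_W\g.
\end{equation}
Put $H_{\mu\nu}=\Omega^{-2}h(Z_\mu,Z_\nu)$ and $(m^{\mu\nu})=(m^0+H)^{-1}$. Both sides of \eqref{eq:reduced} are unchanged if $\g$ and $\g_*$ are multiplied by the same constant, so $\Omega$ enters only through derivatives of $\log\Omega$. By Lemma \ref{lem:frame} the equation takes the form
\begin{equation}\label{eq:wave}
m^{\mu\nu}Z_\mu Z_\nu H=\mathcal N(H,ZH)+f.
\end{equation}
Here $f_{\mu\nu}=2\Ric(\g_*)(Z_\mu,Z_\nu)$ is negligible. The term $\mathcal N$ is a polynomial in $H$, $m^{\mu\nu}$ and $ZH$ with coefficients in $\mathcal B$, and $\mathcal N(0,0)=0$.

We use the standard local theory for such systems \cite[Section 6.4]{Ho}. Smooth data give a unique smooth solution, which can be continued as long as it is bounded in $C^2$ and $|H|\le c_0$, for a small absolute constant $c_0$. Replace $f$ by $\chi(\rho-R)f$, where $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$. Solve towards decreasing $\rho$, with $H=0$ for $\rho\ge R$. All constants below are independent of $R$.

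Suppose that $|H|\le c_0$ and $|ZH|\le1$, and let $m^{\mu\nu}Z_\mu Z_\nu\phi=\varphi$. Multiplying by $Z_0\phi$, integrating by parts and using Lemma \ref{lem:frame}, we get
\begin{equation}\label{eq:energy}
\Big|\frac{d\mathsf E}{d\rho}\Big|\le C\mathsf E+C\mathsf E^{1/2}\|\varphi\|_{L^2},\qquad
\mathsf E=\int_{S^3}-m^{00}(Z_0\phi)^2+m^{ab}Z_a\phi\,Z_b\phi+\phi^2.
\end{equation}
Let $\|H\|_k=\sum_{|I|\le k+1}\|Z^IH\|_{L^2(S^3)}$, where $Z^I$ runs over words in $Z_0,\dots,Z_3$. Commute \eqref{eq:wave} with $Z^I$, $|I|\le k$. The resulting source terms, apart from $Z^I(\chi f)$, are products of derivatives of $H$ with bounded coefficients. No factor has more than $k+1$ derivatives, and at most one has more than $k/2+1$. Hence, as long as $Z^JH$ is bounded for $|J|\le k/2+1$, \eqref{eq:energy} gives for every $M$
$$
\|H\|_k(\rho)\le\int_\rho^R\big(C_k\|H\|_k(\rho')+C_{k,M}e^{-M\rho'}\big)\,d\rho'.
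$$
The constant $C_k$ is not small, but it does not depend on $M$. Taking $M>C_k$, we obtain from Gronwall's inequality
\begin{equation}\label{eq:decay}
\|H\|_k(\rho)\le C'_{k,M}\,e^{-M\rho}.
\end{equation}

The $X_a$ are combinations of the $Z_a$ with coefficients whose derivatives are $O(e^{C\rho})$. So Sobolev's inequality gives $\|Z^JH\|_{L^\infty}\le Ce^{C\rho}\|H\|_{|J|+1}$. Take $k=4$ and assume that $|Z^JH|\le c_0$ for $|J|\le3$. Then \eqref{eq:decay} with $M$ large improves this to $c_0/2$ for $\rho\ge\rho_*$, where $\rho_*$ is independent of $R$. By continuity the solution exists for $\rho\ge\rho_*$. For $k\ge5$, \eqref{eq:decay} at order $k-1$ supplies the pointwise bounds needed at order $k$. Thus \eqref{eq:decay} holds for all $k$ and $M$. Letting $R\to\infty$ along a subsequence, we obtain a smooth negligible solution of \eqref{eq:wave}.

Finally, \eqref{eq:reduced} and the Bianchi identity imply $\Box_{\g}W+\Ric(\g)W=0$. After multiplication by $\Omega^2$, this is a linear system for the $Z$-components of $W$, with the principal part of \eqref{eq:wave} and bounded coefficients. By \eqref{eq:energy}, its energy at $\rho$ is at most $e^{C(R-\rho)}$ times its energy at $R$. Since $W$ is negligible, letting $R\to\infty$ gives $W=0$. Hence $\Ric(\g)=0$.
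\end{proof}

\section{Curvature and symmetries}
It remains to prove (i)--(iv). The term $h$ changes the curvature and the second fundamental forms below only by negligible errors. We orient time so that the singularity lies in the past, and we take $\tau_*$ large.

\begin{proof}[Proof of (i) and (ii)]
The Weingarten map of the slices is $-K/N$. On $J_n$ we have $K=-\diag(v_n)$ up to a small error, which gives (i).

Along a causal curve $\tau$ is monotone, and it tends to infinity at the past end because the slices are compact. Moreover $|dx/d\tau|\le C\max_aN/\alpha_a$, and the element of length is at most $CN\,d\tau$. Both bounds are small, which proves the first assertions of (ii).

In vacuum $\cK=8(|E|^2-|B|^2)$, where, with $k=-K/N$,
$$
E=\Ric(g)+(\tr k)k-k^2,\qquad B=\operatorname{curl}k.
$$
The off-diagonal orthonormal components of $K$ are $\frac14(P_{ab}+P_{ba})\sech(\beta^a-\beta^b)$, which are small. By \eqref{eq:struct}, $N\hat e_a$ is small, and so is every $Nc_{abd}$ except $Nn_{b_n}$ on $I_n$. Hence $N^2E$ and $N^2B$ are diagonal in the orthonormal frame, up to small errors. On $I_n$, with $v=\beta_0'$ and in the order $(b,a,c)=(b_n,a_n,c_n)$, the diagonal entries are
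$$
N^2E_{dd}=-\tfrac12r_b^dA_b^2+v^d(\Sigma v-v^d),\qquad
N^2B=\pm\tfrac12A_b\,(2v^b-v^a-v^c,\ v^c-v^b,\ v^a-v^b).
$$
On $J_n$ the same formulas hold with $A_b=0$ and $v=v_n$. On the hypersurface $\psi_n=0$, \eqref{eq:taub} gives $v=w_n(0,1/u_n,u_n)$ and $A_b=2w_n$. So, up to small errors,
\begin{equation}\label{eq:kretsch}
N^4\cK=\begin{cases}-16\,v_n^1v_n^2v_n^3\,\Sigma v_n\sim\rho^{-4}&\text{on }J_n,\\[2pt]
-16\,w_n^4(u_n-1/u_n)^2\sim-\rho^{-4}&\text{where }\psi_n=0.\end{cases}
\end{equation}
The curve meets both sets for all large $n$, and $N$ is small. This proves (ii).
\end{proof}

For (iii) and (iv) we recover $X_a$ and $s$ from level sets of $\cK$. Let $\bar\tau_n$ be the midpoint of $J_n$. By \eqref{eq:kretsch}, on $J_n$ the function $\log\cK$ equals $4\Sigma(\ell_n+s\xi_n)$ plus a constant independent of $s$, up to a small error. So the part $S_n$ in $J_n\times S^3$ of a suitable level set, with a level independent of $s$, is a graph $\tau=\phi_n(x)$. Up to small errors,
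\begin{equation}\label{eq:graph}
\phi_n=\bar\tau_n-s\,\frac{\Sigma\xi_n}{\Sigma v_n},\qquad
\beta|_{S_n}=\ell_n(\bar\tau_n)+s\hat\xi_n,\qquad \hat\xi_n=\xi_n-\frac{\Sigma\xi_n}{\Sigma v_n}v_n.
\end{equation}
Since $Q(\hat\xi_n)=-1$, we have $|\hat\xi_n|\ge1$. We identify $S_n$ with $S^3$.

\begin{lemma}\label{lem:canon}
For large $n$, $S_n$ is spacelike and its principal curvatures are distinct. There is a frame $X_a^n$ of principal directions with $\nu_1=\nu_2=\nu_3=1$, unique up to signs. The differences
$$
X_a^n-X_a,\qquad \log|X_a^n|+\ell_n^a(\bar\tau_n)+s\hat\xi_n^a
$$
are small, where the length is taken in the induced metric.
\end{lemma}

\begin{proof}
Write $\phi=\phi_n$, which is tempered. Since $N^2g^{-1}$ is small, the induced metric $\tilde g=g-N^2d\phi\otimes d\phi$ equals $g(I+\text{small})$. The second fundamental form is proportional to the Hessian of $\tau-\phi$ restricted to $S_n$, and hence to
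$$
gK+N^2\nabla^2\phi+N^2T.
$$
Here $T$ is a polynomial in $d\phi$, $K$, $N^2g^{-1}$ and first derivatives of $\log N$, so it is tempered. By Lemma \ref{lem:F}, $N^2g^{-1}\nabla^2\phi$ is small on $J_n$. The Weingarten map is therefore $N^{-1}(\diag(v_n)+\text{small})$. The entries of $v_n$ are separated by $c/\rho$, so the eigenvalues are simple and there are eigenvectors of the form $X_a+\text{small}$.

Multiplying these eigenvectors by functions $f_a$ replaces $\nu_1$ by $\nu_1f_2f_3/f_1$, and cyclically. The normalization is thus achieved by $f_1=(\nu_2\nu_3)^{-1/2}$ and cyclically, and this is the only solution up to signs. The $f_a-1$ are small.

The $X_a^n$ are $\tilde g$-orthogonal and $e_a-X_a^n$ is small. So $\tilde g(X_a^n,e_a)=|X_a^n|^2(1+\text{small})$. On the other hand,
$$
\tilde g(X_a^n,e_a)=A_a\theta^a(X_a^n)-N^2d\phi(X_a^n)\,d\phi(e_a)=A_a(1+\text{small}).
$$
Now use \eqref{eq:graph}.
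\end{proof}

\begin{proof}[Proof of (iii) and (iv)]
A Killing field $Y$ on $(\tau',\infty)\times\mathcal U$ annihilates $\cK$, so it is tangent to $S_n$ for large $n$. Its restriction $Y_n$ preserves both fundamental forms. By Lemma \ref{lem:canon},
$$
[Y_n,X_a^n]=0,\qquad Y_n|X_a^n|=0\qquad\text{on }\mathcal U.
$$
The first relation is a linear ODE for $Y_n$ along any curve, with uniformly smooth coefficients. Suppose that $Y_n\not\equiv0$ for all large $n$, and normalize $Y_n$ to have unit size at a fixed point of $\mathcal U$. A subsequence converges locally smoothly to a nonzero field $Y_\infty$ commuting with the $X_a$, which is therefore right invariant. The second relation gives $\hat\xi_nY_ns\to0$, so $Y_\infty s=0$ on $\mathcal U$. This contradicts the hypothesis. Hence $Y$ vanishes on a piece of some $S_n$. There $\nabla^{\g}Y$ vanishes in tangential directions, and so entirely by antisymmetry. Thus $Y=0$, which proves (iii).

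For (iv), let $\Phi$ be the embedding. In either spacetime the logarithm of the mean curvature of the slices is
$$
\Sigma\ell(\tau)-\log\rho+O(1),
$$
where $\ell$ is the broken line of Section 2. The logarithm of the mean curvature of $S_n$ is the same expression at $\bar\tau_n$. At a maximum of $\tau$ on $\Phi(S_n)$, the mean curvature of $\Phi(S_n)$ is at least that of the slice, and at a minimum it is at most that of the slice. The $\rho$-derivative of $\Sigma\ell-\log\rho$ is bounded below by a positive constant. It follows that $\rho=\sqrt{\bar\tau_n}+O(1)$ on $\Phi(S_n)$.

So $\Phi(S_n)$ lies in $J_n\times S^3$, and it coincides with the level set $\tilde S_n$ of the second spacetime. By Lemma \ref{lem:canon}, the induced diffeomorphisms $\Phi_n$ of $S^3$ take $X_a^n$ to $\pm\tilde X_a^n$, and $(\tilde s\circ\Phi_n-s)\hat\xi_n\to0$. The $\Phi_n$ and their inverses have uniformly bounded derivatives. A subsequence converges to a diffeomorphism with the properties stated in (iv).
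\end{proof}

\end{document}
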